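\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools,enumitem,fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\sech}{sech}

\title{Repeated collisions of two-bubble solutions \\ for energy-critical wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The pure two-bubble solution of the $k$-equivariant wave map equation is known to scatter in the opposite time direction. We describe what happens in between when $k$ is large. The bubbles survive their first collision: they pass through each other, separate and meet again, at least $ck$ times. Each of these collisions is almost elastic and follows an explicit profile. In particular, the one-pass property fails for the family of two-bubbles, at exactly the threshold energy. We also compute the recoil produced by each collision, which shows that $k$ is the right order for the number of almost elastic collisions. The proof uses an almost conserved quantity built from the Lax pair of the sine-Gordon equation.
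\end{abstract}

\maketitle

\section{Introduction}
\subsection{Equivariant wave maps}
A $k$-equivariant wave map from $\bR^{1+2}$ to $\mathbb S^2$ is determined by its polar angle $u(t,r)$, which solves
\begin{equation}\label{eq:wm}
\partial_t^2u=\partial_r^2u+\frac1r\partial_ru-\frac{k^2}{2r^2}\sin(2u),\qquad r>0.
\end{equation}
We work with maps of degree $0$. For $\bs u=(u,\dot u)$, the conserved energy and the energy norm are
\[
E(\bs u):=\pi\int_0^\infty\Big(\dot u^2+(\partial_ru)^2+\frac{k^2}{r^2}\sin^2u\Big)r\ud r,\qquad
\|\bs u\|^2:=\frac1k\int_0^\infty\Big(\dot u^2+(\partial_ru)^2+\frac{k^2}{r^2}u^2\Big)r\ud r.
\]
The \emph{bubbles} are the stationary solutions $\bs W_\lambda=(2\arctan((r/\lambda)^k),0)$, of energy $4\pi k$. The factor $1/k$ in the norm makes the size of a bubble independent of $k$. We measure the distance to the family of decoupled two-bubbles by
\[
d(\bs u):=\inf\big\{\|\bs u-\iota(\bs W_\lambda-\bs W_\mu)\|+(\lambda/\mu)^{k/2}:\ \iota=\pm1,\ 0<\lambda<\mu\big\}.
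\]

For $k\ge3$, Jendrej \cite[Theorem 2]{J19} constructed a \emph{pure two-bubble}: a solution $\bs u$ of \eqref{eq:wm} such that
\begin{equation}\label{eq:past}
\|\bs u(t)-(\bs W_{\lambda(t)}-\bs W_1)\|+\lambda(t)\to0\qquad\text{as }t\to-\infty.
\end{equation}
Its energy is $8\pi k$, which is the threshold for scattering in degree $0$. Jendrej and Lawrie proved that it is unique for $k\ge4$ \cite{JL23}, and they determined its final state.

\begin{theorem}[\cite{JL18}]\label{thm:JL}
Let $k\ge2$. Every solution of \eqref{eq:wm} of degree $0$ and energy $8\pi k$ is global, and it scatters in at least one time direction.
\end{theorem}

Thus a solution satisfying \eqref{eq:past} scatters as $t\to+\infty$. The threshold dynamics for $k=1$ were described by Rodriguez \cite{Rod21}. More generally, only stationary solutions are pure multi-bubbles in both time directions, see \cite{DKMM22} for $k=1$ and \cite[Proposition 1.6]{JL25} for all $k$. This inelasticity is closely tied to the soliton resolution theorem proved in these two papers. Solutions with arbitrarily many bubbles were constructed by Hwang and Kim \cite{HK26} and by Krieger and Palacios \cite{KP26}.

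These results do not describe the collision itself. It takes place far from the family of two-bubbles, and the cited works handle it by compactness and virial arguments. A natural guess is that the bubbles meet once and are destroyed. This is what the \emph{one-pass theorems} of Nakanishi and Schlag \cite{NS11} and of Krieger, Nakanishi and Schlag \cite{KNS13} would suggest. In their setting, a solution with energy close to the threshold cannot come back to the ground states once it has been ejected from their neighborhood. We show that the two-bubble behaves very differently.

\subsection{Main results}
For $\mu>0$ and $\tau\in\bR$ we define the \emph{collision profile}
\[
\bs S_\mu(\tau):=\Big(S_\mu(\tau),\frac kr\,\partial_\tau S_\mu(\tau)\Big),\qquad
S_\mu(\tau,r):=2\arctan\Big(\frac{2\tau}{(r/\mu)^k+(r/\mu)^{-k}}\Big).
\]
Its energy is $8\pi k$. For $\tau\to\pm\infty$ it approaches a two-bubble of sign $\iota=\pm1$. At $\tau=0$ its first component vanishes and all the energy is kinetic.

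\begin{mainthm}\label{thm:main}
For every $\varepsilon>0$ there exist $T\ge1/\varepsilon$ and $c>0$ with the following property. Let $k\ge3$, let $\bs u$ be a solution of \eqref{eq:wm} satisfying \eqref{eq:past}, and let $n:=\lfloor ck\rfloor$. Then there are times $t_1<\dots<t_n$ and scales $\mu_1,\dots,\mu_n>0$ such that the intervals $I_j:=[t_j-T\mu_j/k,\ t_j+T\mu_j/k]$ are pairwise disjoint and
\begin{align}
\big\|\bs u(t_j+\tau\mu_j/k)-(-1)^j\bs S_{\mu_j}(\tau)\big\|&\le\varepsilon&&\text{for }|\tau|\le T,\ 1\le j\le n,\label{eq:main1}\\
d(\bs u(t))&\le\varepsilon&&\text{for }t\le t_n,\ t\notin I_1\cup\dots\cup I_n.\label{eq:main2}
\end{align}
\end{mainthm}

\begin{remark}
If $\varepsilon\le\frac12$, then $d(\bs u(t_j))\ge2$. So the solution travels from $\{d\le\varepsilon\}$ to $\{d\ge2\}$ and back a number of times proportional to $k$. Hence no one-pass theorem can hold for two-bubbles with neighborhoods independent of $k$. Likewise, the number of collisions cannot be bounded in terms of the ratio of the total energy to the energy of a bubble, which here equals $2$.
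\end{remark}

Our second result identifies a cumulative effect of the collisions. Fix a smooth function $\vartheta:\bR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and set
\[
\cP(\bs u,\mu):=-\frac1{k\mu}\int_0^\infty\vartheta\Big(\log\frac r\mu\Big)\,\dot u\,\partial_ru\ r^2\ud r.
\]
If the energy $8\pi k$ is concentrated near the circle $r=\mu$, then $\cP/4$ is approximately its mean outward velocity.

\begin{mainthm}\label{thm:recoil}
In Theorem~\ref{thm:main} we can require in addition that
\begin{equation}\label{eq:recoil}
\Big|\cP(\bs u(t_j),\mu_j)-\frac{2\pi^2}k\Big(j-\frac12\Big)\Big|\le\varepsilon\,\frac jk\qquad\text{for }1\le j\le n.
\end{equation}
Consequently, there are universal constants $c_0,j_0>0$ such that, if $\varepsilon$ is small enough, then
\begin{equation}\label{eq:sharp}
\inf_{\iota=\pm1,\ \mu>0,\ \tau\in\bR}\|\bs u(t_j)-\iota\bs S_\mu(\tau)\|\ge c_0\,\frac jk\qquad\text{for }j_0\le j\le n.
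\end{equation}
\end{mainthm}

Together, the theorems show that as $k\to\infty$ the $j$-th collision converges to the explicit profile if $j=o(k)$, and that it does not if $j/k$ tends to a small positive limit.

\begin{remark}
We do not obtain a complete description of the annihilation. The theorems are empty for small $k$, and they cover only the first $ck$ collisions. A formal adiabatic computation suggests how the process continues. The pair should become a sine-Gordon breather of frequency $\cos\gamma$, located on an expanding circle of radius $\mu$, with $\gamma\mu$ constant and $\mu'=\cos\gamma$. It would make about $\frac k\pi\int_0^{\pi/2}\frac{\sin\gamma}\gamma\ud\gamma$ half-oscillations as $\gamma$ decreases from $\pi/2$ to $0$. This prediction agrees with \eqref{eq:recoil}, but we do not prove it.
\end{remark}

We now explain the idea of the proof. In the variable $x=k\log r$, equation \eqref{eq:wm} is the sine-Gordon vector field multiplied by a slowly varying function of $x$, and $\bs S$ is the explicit kink-antikink solution of sine-Gordon with zero asymptotic velocity. A perturbation argument therefore handles one collision. Iterating it loses a constant factor at each step, and gives no control on the long intervals between collisions.

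We use instead the transmission coefficient of the sine-Gordon Lax operator, evaluated at the spectral parameter of a kink at rest. A localized version $\cA$ of this coefficient tends to $0$ as $t\to-\infty$. It changes by $O(1/k)$ during one collision and the following separation, however long the separation lasts. On the other hand, a B\"acklund transformation shows that a state of threshold energy with $\cA$ small must be close to the collision profile. This restores the accuracy before each new collision.

The Lax pair goes back to \cite{AKNS73}, see also \cite{FT87}. Following the scattering data under a perturbation is the principle of the formal soliton perturbation theory \cite{MS78,KM89}. B\"acklund transformations were used in the energy space by Mu\~noz and Palacios \cite{MP19}. The logarithmic variable appears in the coercivity arguments of \cite{GKT07,J19}. The corrected momentum in Lemma~\ref{lem:virial} is adapted from \cite{JL18} and from the work of Jendrej, Kowalczyk and Lawrie on kink-antikink pairs \cite{JKL22}.

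\subsection{Structure of the paper}
Section~\ref{sec:limit} treats separately a single collision and a single period of separation, with constants independent of $k$. Section~\ref{sec:invariant} is devoted to $\cA$. Both theorems are proved in Section~\ref{sec:bootstrap}. Appendix~\ref{sec:cauchy} justifies the differential identities for solutions of finite energy.

\subsection{Notation}
Constants in $\lesssim$ and $O(\cdot)$ never depend on $k$. Their dependence on other parameters is indicated by a subscript. We write $f(v):=\frac12\sin(2v)$ and use the identity
\begin{equation}\label{eq:trig}
f(a)+f(b)-f(a+b)=2\sin a\,\sin b\,\sin(a+b).
\end{equation}

\section{The sine-Gordon limit}\label{sec:limit}
\subsection{Change of variables}
Let $x:=k\log r$, $v:=u$, $p:=\frac rk\dot u$ and $\bs v:=(v,p)$. Then \eqref{eq:wm} reads
\begin{equation}\label{eq:v}
v_t=Np,\qquad p_t=N\big(v_{xx}-f(v)\big),\qquad\text{where } N(x):=ke^{-x/k},\quad N'=-\frac Nk.
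\end{equation}
We have $\|\bs u\|=\|\bs v\|_{H^1\times L^2}$, which we denote $\|\bs v\|$, and we write $d(\bs v):=d(\bs u)$. Moreover $E(\bs u)=2\pi k\,\cE(\bs v)$, where
\[
\cE(\bs v):=\int_\bR e(v,p)\ud x,\qquad e(v,p):=\tfrac12\big(p^2+v_x^2+\sin^2v\big).
\]
The threshold energy is $\cE=4$. A bubble becomes a translate of the kink $H(x):=2\arctan e^x$, which satisfies $H'=\sin H=\sech x$. The collision profile $\bs S_\mu$ becomes the translate by $k\log\mu$ of
\[
\bs S(\tau)=(S,S_\tau),\qquad S(\tau,x):=2\arctan(\tau\sech x).
\]
This is a classical solution of $S_{\tau\tau}=S_{xx}-f(S)$, with $\cE(\bs S(\tau))=4$. Direct computations give
\begin{equation}\label{eq:S}
S(\sinh y,x)=H(x+y)-H(x-y),\qquad\|S_\tau(\tau)\|_{L^2}\lesssim\frac1{1+|\tau|},\qquad\iint_{\bR^2}S_\tau^2\ud x\ud\tau=2\pi^2.
\end{equation}
The functional $d$ is $1$-Lipschitz and $d(\bs v)\ge\|p\|_{L^2}$. Hence $d_S(\tau):=d(\bs S(\tau))$ is continuous, even and positive. By \eqref{eq:S}, it tends to $0$ as $|\tau|\to\infty$. None of these objects depends on $k$.

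\subsection{Bounds on the error during one collision}
\begin{lemma}\label{lem:collision}
For every $T>0$ there is $C_T$ with the following property. Let $\bs v$ be a global solution of \eqref{eq:v}, let $t_0,y\in\bR$ and $|\tau_0|\le T$, and set $\tau(t):=\tau_0+N(y)(t-t_0)$. If
\[
\delta:=\|\bs v(t_0)-\bs S(\tau_0,\cdot-y)\|+\frac1k\le\frac1{C_T},
\]
then $\|\bs v(t)-\bs S(\tau(t),\cdot-y)\|\le C_T\delta$ whenever $|\tau(t)|\le T$.
\end{lemma}
\begin{proof}
We translate $y$ to $0$ and use $\tau$ as the time variable. This replaces $N$ by $\nu(x):=e^{-x/k}$. The difference $(h,q):=\bs v-\bs S$ satisfies
\[
h_\tau=\nu q+(\nu-1)S_\tau,\qquad q_\tau=\nu\big(h_{xx}-f(S+h)+f(S)\big)+(\nu-1)S_{\tau\tau}.
\]
Therefore
\begin{align*}
\frac{\mathrm d}{\mathrm d\tau}\cE(h,q)={}&\int\nu q\big(f(h)+f(S)-f(S+h)\big)\\
&+\int\Big((\nu-1)S_{\tau\tau}q+\big((\nu-1)S_\tau\big)_xh_x+(\nu-1)S_\tau f(h)\Big).
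\end{align*}
For $|\tau|\le T$, the function $S$ and its derivatives are $O_T(e^{-|x|})$. Also $|\nu-1|+|\nu'|\lesssim k^{-1}(1+|x|)e^{|x|/2}$. By \eqref{eq:trig}, the right side is $O_T\big(\cE(h,q)+k^{-1}\cE(h,q)^{1/2}\big)$. Gronwall's inequality gives $\cE(h,q)\lesssim_T\delta^2$. Finally, $\cE(h,q)$ is comparable to $\|(h,q)\|^2$ when it is small.
\end{proof}

\subsection{Modulation}
Given $x_1<x_2$, we write
\[
H_j:=H(\cdot-x_j),\qquad V:=H_1-H_2,\qquad z:=x_2-x_1,\qquad\theta:=e^{-z/2}.
\]
By \eqref{eq:trig}, the interaction term is
\begin{equation}\label{eq:Phi}
\Phi:=V''-f(V)=-2\sin H_1\sin H_2\sin V\le0.
\end{equation}
For large $z$ it follows that $\|\Phi\|_{L^2}\lesssim\theta^2$ and $-\int\Phi H_1'\gtrsim\theta^2$.

\begin{lemma}\label{lem:mod}
There is $\eta_0>0$ such that every $\bs v$ with $\cE(\bs v)\le4$ and $d(\bs v)\le\eta_0$ has a unique decomposition $\iota v=V+g$ with $\iota=\pm1$, $g$ small, $z$ large and $\int gH_1'=\int gH_2'=0$. It satisfies
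\begin{equation}\label{eq:coer}
\|g\|_{H^1}+\|p\|_{L^2}\lesssim\theta,\qquad d(\bs v)\lesssim\theta\lesssim d(\bs v).
\end{equation}
Along a solution of \eqref{eq:v} satisfying these assumptions on a time interval, $\iota$ is constant, the functions $x_j(t)$ are $C^1$, and
\begin{equation}\label{eq:mod}
|x_1'|+|x_2'|\lesssim N(x_1)\,\theta.
\end{equation}
\end{lemma}
\begin{proof}
The implicit function theorem gives the decomposition, with $\|g\|_{H^1}+\theta\lesssim d(\bs v)$. By \eqref{eq:S}, $\cE(V,0)=4+O(\theta^2)$. Hence
\[
4\ge\cE(\bs v)=4+O(\theta^2)-\int\Phi g+\frac12\int\big(p^2+g_x^2+f'(V)g^2\big)+O(\|g\|_{H^1}^3).
\]
The operator $-\partial_x^2+f'(H)=-\partial_x^2+1-2\sech^2x$ is nonnegative, and $0$ is an isolated simple eigenvalue with eigenfunction $H'$. A partition of unity separating $x_1$ from $x_2$ shows that, for large $z$, the quadratic form controls $\|g\|_{H^1}^2+\|p\|_{L^2}^2$. This gives \eqref{eq:coer}.

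We may assume $\iota=1$. Then
\begin{equation}\label{eq:gt}
g_t=Np+x_1'H_1'-x_2'H_2'.
\end{equation}
Differentiating the orthogonality conditions gives a diagonally dominant system for $(x_1',x_2')$. Its right side is bounded by $\sum_j\|NH_j'\|_{L^2}\|p\|_{L^2}\lesssim N(x_1)\theta$.
\end{proof}

\subsection{A virial estimate between collisions}
\begin{lemma}\label{lem:virial}
There are universal constants $\eta_1\in(0,\eta_0]$ and $k_1$ with the following property. Let $k\ge k_1$, and let $\bs v$ be a solution of \eqref{eq:v} with $\cE(\bs v)\le4$ and $d(\bs v(t))\le\eta\le\eta_1$ on an interval $J$, possibly unbounded. Then
\[
\int_JN(x_1(t))\,\theta(t)^2\ud t\lesssim\eta.
\]
\end{lemma}
\begin{proof}
Assume $\iota=1$ and write $N_1:=N(x_1)$. Let $L$ be a large constant, $k\ge2L$, and $\chi(x):=\vartheta(|x-x_1|/L)$. Consider
\[
b(t):=\int e^{(x-x_1)/k}\,p\,(H_1'+\chi g_x)\ud x.
\]
By \eqref{eq:coer}, $|b|\lesssim\theta\lesssim\eta$. The weight satisfies $e^{(x-x_1)/k}N=N_1$. Using \eqref{eq:v} and \eqref{eq:gt}, we obtain
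\begin{align*}
b'={}&N_1\int\big(v_{xx}-f(v)\big)(H_1'+\chi g_x)-N_1\int\Big(\frac{\chi_x}2+\frac\chi k\Big)p^2-\frac{x_1'}k\,b\\
&+\int e^{(x-x_1)/k}\,p\,\big(x_1'(\chi-1)H_1''-x_2'\chi H_2''-x_1'\chi_xg_x\big).
\end{align*}
By \eqref{eq:coer} and \eqref{eq:mod}, all the terms except the first are $O\big((L^{-1}+e^{2L-z})N_1\theta^2\big)$.

In the first term we insert $v_{xx}-f(v)=\Phi+g_{xx}-\big(f(V+g)-f(V)\big)$ and expand in powers of $g$. The term of order zero is $\int\Phi H_1'$. Since $H_1'''=f'(H_1)H_1'$ and $|f'(H_1)-f'(V)|\lesssim\sin H_2$, the linear terms are
\[
\int\Phi\chi g_x+\int\big(f'(H_1)-f'(V)\big)H_1'g=O(z\theta^3).
\]
After integration by parts, the quadratic terms are
\[
\frac12\int\chi_x\big(f'(V)g^2-g_x^2\big)+\frac12\int f''(V)(\chi V'-H_1')g^2=O\big((L^{-1}+e^{2L-z})\theta^2\big).
\]
The remainder is $O(\theta^3)$. We fix $L$ large and then $\eta_1$ small. By \eqref{eq:Phi} we get $-b'\gtrsim N_1\theta^2$, and it remains to integrate.
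\end{proof}

\section{An almost conserved quantity}\label{sec:invariant}
\subsection{The linear system}
Let $\bs v\in H^1\times L^2$. We introduce the traceless matrices
\[
U:=\frac12\begin{pmatrix}-\cos v&p\\-p&\cos v\end{pmatrix},\qquad
B:=\frac12\begin{pmatrix}0&v_x-\sin v\\-v_x-\sin v&0\end{pmatrix}.
\]
One computes
\[
B_x+[B,U]=\frac12\begin{pmatrix}p\sin v&v_{xx}-f(v)\\-v_{xx}+f(v)&-p\sin v\end{pmatrix}.
\]
Thus solutions of \eqref{eq:v} satisfy
\begin{equation}\label{eq:lax}
U_t=N\big(B_x+[B,U]\big).
\end{equation}
For constant $N$, this is the zero curvature form of the sine-Gordon equation.

Set $m_+:=\cos^2(v/2)$ and $m_-:=\sin^2(v/2)\in L^1$. We use two solutions of $\Psi_x=U\Psi$, written as $e^{-x/2}\psi$ and $e^{x/2}\phi$. They are determined by
\begin{align}
\psi_1'&=m_-\psi_1+\tfrac p2\psi_2,&\psi_2'&=m_+\psi_2-\tfrac p2\psi_1,&\psi(+\infty)&=(1,0),\label{eq:psi}\\
\phi_1'&=-m_+\phi_1+\tfrac p2\phi_2,&\phi_2'&=-m_-\phi_2-\tfrac p2\phi_1,&\phi(a)&=(0,1).\label{eq:phi}
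\end{align}
The function $\phi$ depends on a parameter $a\in\bR$ and is considered only on $[a,\infty)$.

To construct $\psi$, we solve
\[
\psi_1(x)=1-\int_x^\infty\Big(m_-\psi_1+\frac p2\psi_2\Big),\qquad
\psi_2(x)=\frac12\int_x^\infty e^{-\int_x^{x'}m_+}\,(p\psi_1)(x')\ud x'
\]
by contraction in $L^\infty\times(L^2\cap L^\infty)$ on a half-line where $\|m_-\|_{L^1}+\|p\|_{L^2}$ is small. We then continue the solution to $\bR$. The identities
\begin{equation}\label{eq:mono}
(|\psi|^2)'=2(m_-\psi_1^2+m_+\psi_2^2),\qquad(|\phi|^2)'=-2(m_+\phi_1^2+m_-\phi_2^2),
\end{equation}
together with $m_++m_-=1$, imply
\begin{equation}\label{eq:rough}
|\psi|\le1,\qquad|\phi|\le1,\qquad\|\psi_2\|_{L^2}+\|\phi_1\|_{L^2}\lesssim1+\|v\|_{L^2}.
\end{equation}
Replacing $\bs v$ by $-\bs v$ changes only the signs of $\psi_2$ and $\phi_1$.

\begin{lemma}\label{lem:flux}
Along a solution of \eqref{eq:v} we have, in the sense of distributions in $(t,a)$,
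\begin{equation}\label{eq:flux}
\partial_t\psi_1(a)=\frac12\big(N(v_x-\sin v)\psi_2\big)(a)-\frac1{2k}\int_a^\infty NF_a\ud x,
\end{equation}
where $F_a:=(v_x-\sin v)\phi_2\psi_2+(v_x+\sin v)\phi_1\psi_1$.
\end{lemma}
\begin{proof}
By Appendix~\ref{sec:cauchy}, we may assume that $\bs v$ is smooth and vanishes for large $x$. Let $\Psi:=e^{-x/2}\psi$ and $\Xi:=\Psi_t-NB\Psi$. Then $\Xi=0$ for large $x$, and \eqref{eq:lax} gives
\[
\Xi_x=U\Xi+\frac NkB\Psi.
\]
Since $U$ is traceless,
\[
\partial_x\det(e^{x/2}\phi,\Xi)=\frac Nk\det(\phi,B\psi)=-\frac N{2k}F_a.
\]
At $x=a$, the determinant on the left equals $-\partial_t\psi_1+\frac12N(v_x-\sin v)\psi_2$. Integration over $[a,\infty)$ gives \eqref{eq:flux}.
\end{proof}

For the sine-Gordon equation, $\psi_1(-\infty)$ is conserved. Our $N$ is unbounded at $-\infty$, so we use an average of $\psi_1$ instead. Fix $\zeta\in C_0^\infty((-2,-1))$ with $\zeta\ge0$ and $\int\zeta=1$, and define
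\[
\cA(\bs v,y):=\frac1k\int\zeta\Big(\frac{a-y}k\Big)\psi_1(a)\ud a.
\]
Directly from the definition and \eqref{eq:rough},
\begin{equation}\label{eq:Ay}
|\cA(\bs v,y)|+k|\partial_y\cA(\bs v,y)|\lesssim\sup_{a\le y}|\psi_1(a)|\le1.
\end{equation}
We have $N\le e^2N(y)$ on $[y-2k,\infty)$. Hence Lemma~\ref{lem:flux} gives, for fixed $y$,
\begin{equation}\label{eq:At}
\Big|\ddt\cA(\bs v(t),y)\Big|\lesssim\frac{N(y)}k\Big(\int_{-\infty}^y|v_x-\sin v|\,|\psi_2|+\sup_{a\le y}\int_a^\infty|F_a|\Big).
\end{equation}
In particular, by \eqref{eq:rough},
\begin{equation}\label{eq:Acoll}
\Big|\ddt\cA(\bs v(t),y)\Big|\lesssim\frac{N(y)}k\big(1+\|v(t)\|_{H^1}^2\big).
\end{equation}

\subsection{Variation between collisions}
When the bubbles are far apart, we need a bound that can be integrated by means of Lemma~\ref{lem:virial}. It must therefore be quadratic in $\theta$.

\begin{proposition}\label{prop:A}
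Under the assumptions of Lemma~\ref{lem:virial},
\[
|\cA(\bs v(t),x_1(t))|\lesssim\theta^2,\qquad\Big|\ddt\cA(\bs v(t),x_1(t))\Big|\lesssim\frac{N(x_1)}k\,\theta^2.
\]
In particular, the total variation of $\cA(\bs v(t),x_1(t))$ on $J$ is $O(\eta/k)$.
\end{proposition}
\begin{proof}
Assume $\iota=1$ and let $I:=[x_1,x_2]$.

\smallskip\noindent\textbf{Step 1} (Bounds on $\phi$ and $\psi$).
We claim that, uniformly in $a\le x_1$,
\begin{align}
\|\phi_1\|_{L^\infty}+\|\phi_1\|_{L^2(I^c)}&\lesssim\theta,&\|\phi_2\|_{L^2(I)}&\lesssim1,&|\phi_2(x)|&\lesssim\theta^2+e^{x_1-x}\ \text{ for }x\ge x_1,\label{eq:phib}\\
\|\psi_2\|_{L^\infty}+\|\psi_2\|_{L^2(I^c)}&\lesssim\theta,&\|\psi_1\|_{L^2(I)}&\lesssim1,&|\psi_1(x)|&\lesssim\theta^2+e^{x-x_2}\ \text{ for }x\le x_2.\label{eq:psib}
\end{align}
We have $m_-\lesssim V^2+g^2$ and $m_+\lesssim(\pi-V)^2+g^2$, hence $\int_{I^c}m_-+\int_Im_+\lesssim1$. So the propagator of the first equation in \eqref{eq:phi}, from $x'$ to $x\ge x'$, is $O(e^{x'-x})$ on each component of $I^c$. The propagator of the second equation is $O(e^{x'-x})$ on $I$. Both are bounded by $1$ everywhere. We apply Duhamel's formula on three successive intervals. We use $\|p\|_{L^2}\lesssim\theta$ and the fact that convolution with $e^{-|x|}$ maps $L^2$ to $L^2\cap L^\infty$.

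On $[a,x_1]$, the bound $|\phi_2|\le1$ gives $\|\phi_1\|_{L^2\cap L^\infty}\lesssim\theta$.

On $I$ we have
\begin{equation}\label{eq:duh}
|\phi_2(x)|\lesssim e^{x_1-x}+\int_{x_1}^xe^{x'-x}|p\phi_1|(x')\ud x'.
\end{equation}
Since $|\phi_1|\le1$, this gives $\|\phi_2\|_{L^2(I)}\lesssim1$. It follows that on $I$
\[
|\phi_1|\le|\phi_1(x_1)|+\|p\|_{L^2}\|\phi_2\|_{L^2(I)}\lesssim\theta.
\]
Returning to \eqref{eq:duh}, we get $|\phi_2|\lesssim e^{x_1-x}+\theta^2$ on $I$.

On $[x_2,\infty)$, the bounds $|\phi_1(x_2)|\lesssim\theta$ and $|\phi_2|\le1$ give $\|\phi_1\|_{L^2\cap L^\infty}\lesssim\theta$. Therefore, on this interval,
\[
|\phi_2|\le|\phi_2(x_2)|+\int_{x_2}^\infty|p\phi_1|\lesssim\theta^2.
\]
This proves \eqref{eq:phib}. Reflecting $x$ and exchanging the components turns \eqref{eq:psi} into \eqref{eq:phi} with $a=-\infty$, so the same argument gives \eqref{eq:psib}.

\smallskip\noindent\textbf{Step 2} (Bounds on the flux).
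Since $H_j'=\sin H_j$, we have
\[
|V'-\sin V|\lesssim e^{-|x-x_2|},\qquad|V'+\sin V|\lesssim e^{-|x-x_1|}.
\]
Moreover, $v_x\mp\sin v$ differs from $V'\mp\sin V$ by $O(\theta)$ in $L^2$. Treating $I$ and $I^c$ separately in Step 1, we find $\|\phi_2\psi_2\|_{L^2}\lesssim\theta$. Step 1 also gives $\int_a^\infty e^{-|x-x_2|}|\phi_2|\lesssim z\theta^2\lesssim\theta$. Hence
\[
\int_a^\infty|v_x-\sin v|\,|\phi_2\psi_2|\lesssim\theta\|\phi_2\psi_2\|_{L^2}+\|\psi_2\|_{L^\infty}\int_a^\infty e^{-|x-x_2|}|\phi_2|\lesssim\theta^2.
\]
The other half of $F_a$ is estimated symmetrically. Similarly, $\int_{-\infty}^{x_1}|v_x-\sin v||\psi_2|\lesssim\theta^2$. So for $y=x_1$ the right side of \eqref{eq:At} is $O(N(x_1)\theta^2/k)$.

Finally, $|\psi_1|\lesssim\theta^2$ on $(-\infty,x_1]$. By \eqref{eq:Ay} and \eqref{eq:mod}, we get $|\cA|\lesssim\theta^2$ and $|x_1'\partial_y\cA|\lesssim N(x_1)\theta^3/k$.
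\end{proof}

\subsection{Rigidity}
\begin{proposition}\label{prop:rigid}
For all $K,\varepsilon'>0$ there is $\delta>0$, independent of $k$, with the following property. Suppose that $\cE(\bs v)\le4$, $\|v\|_{H^1}\le K$, and $|\cA(\bs v,y)|\le\delta$ for some $y$. Then
\[
\|\bs v-\sigma\bs S(\tau_0,\cdot-y_0)\|\le\varepsilon'\qquad\text{for some }\sigma=\pm1\text{ and }\tau_0,y_0\in\bR.
\]
\end{proposition}
\begin{proof}
Since $\cA$ is an average of the continuous real function $\psi_1$, there is a point $a$ with $|\psi_1(a)|\le\delta$. This is the only information we use, and it does not involve $k$. So consider a sequence $\bs v_n$ with $\cE(\bs v_n)\le4$ and $\|v_n\|_{H^1}\le K$, and points $a_n$ at which the corresponding functions $\psi_1$ tend to $0$. It suffices to show that a subsequence of $\bs v_n$ converges to some $\bs S(\tau_0)$, up to translations and sign. We omit the index $n$ in the first step.

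\smallskip\noindent\textbf{Step 1} (B\"acklund transformation).
On $[a,\infty)$, write $\phi=\rho\,(\sin\frac w2,\cos\frac w2)$ with $\rho(a)=1$ and $w(a)=0$. By \eqref{eq:phi} and \eqref{eq:mono},
\[
w_x=p-\cos v\sin w,\qquad(\log\rho)_x=-\tfrac12(1-\cos v\cos w).
\]
The Wronskian $\phi_2\psi_1-\phi_1\psi_2$ is constant and equal to $\psi_1(a)$. Also $\phi_1\in H^1$ tends to $0$ at $+\infty$. Hence $\rho(+\infty)=|\psi_1(a)|$. Since $1-\cos v\cos w\le(1-\cos v)+(1-\cos w)$, we deduce
\begin{equation}\label{eq:long}
\int_a^\infty(1-\cos w)\ge2\log\frac1{|\psi_1(a)|}-K^2.
\end{equation}

Define $q:=v_x-\sin v\cos w$, so that
\begin{equation}\label{eq:BT}
p=w_x+\cos v\sin w,\qquad v_x=q+\sin v\cos w.
\end{equation}
Squaring these relations gives the pointwise identity
\[
e(v,p)=e(w,q)-\partial_x(\cos v\cos w).
\]
In addition, $\int_{-\infty}^ae(v,p)\ge\big|\int_{-\infty}^av_x\sin v\big|=1-\cos v(a)$. Therefore, for every $X>a$,
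\begin{equation}\label{eq:bog}
\int_a^Xe(w,q)+1-\cos v(X)\cos w(X)\le4.
\end{equation}
In particular, $\int_a^\infty\sin^2w\le8$.

\smallskip\noindent\textbf{Step 2} (The function $w_n$ approaches a kink).
Where $\cos w_n>0$, we have $1-\cos w_n\le\sin^2w_n$. So by \eqref{eq:long} the measure of the set $\{\cos w_n\le0\}$ tends to infinity. The integral of $\sin^2w_n+v_n^2$ is bounded. We can thus choose $X_n$ in this set with $\cos w_n(X_n)\to-1$ and $v_n(X_n)\to0$. Replacing $(\bs v_n,w_n,q_n)$ by its opposite if necessary, we may assume that $w_n(X_n)\ge\pi-o(1)$. Now \eqref{eq:bog} yields
\[
2+o(1)\ge\int_{a_n}^{X_n}e(w_n,q_n)=\frac12\int_{a_n}^{X_n}\Big(q_n^2+\big(w_n'-|\sin w_n|\big)^2\Big)+\int_0^{w_n(X_n)}|\sin s|\ud s.
\]
The last integral is at least $2-o(1)$. Hence $q_n$ and $w_n'-|\sin w_n|$ tend to $0$ in $L^2(a_n,X_n)$.

Translate so that $a_n<0<X_n$ and $w_n(0)=\pi/2$. By Gronwall's inequality, $w_n-H\to0$ uniformly on $[a_n,X_n]\cap[-R,R]$ for every $R$. Since $0<H<\pi$, this forces $a_n\to-\infty$ and $X_n\to\infty$. Thus $w_n\to H$ in $H^1_{\mathrm{loc}}$.

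\smallskip\noindent\textbf{Step 3} (Identification of the limit).
Along a subsequence, $\bs v_n\rightharpoonup(v,p)$ in $H^1\times L^2$ and $v_n\to v$ locally uniformly. Passing to the limit in \eqref{eq:BT} gives
\[
p=(1+\cos v)\sech x,\qquad v_x=-\tanh x\,\sin v.
\]
Since $v\in H^1$, the second equation implies $v=2\arctan(\tau_0\sech x)$ for some $\tau_0\in\bR$. The first one then gives $(v,p)=\bs S(\tau_0)$.

The limit has energy $4\ge\cE(\bs v_n)$. Therefore $p_n$, $v_n'$ and $\sin v_n$ converge strongly in $L^2$. In particular, the energy of $\bs v_n$ outside a large interval is uniformly small. Since $v_n(\pm\infty)=0$, we have $|v_n|\lesssim|\sin v_n|$ there. So $v_n$ also converges in $L^2$.
\end{proof}

\section{Bootstrap control of the collisions}\label{sec:bootstrap}
\subsection{The localized momentum}
Let $\Omega(s):=e^s\vartheta(s)$. This function and its derivative are bounded. With $y=k\log\mu$, the functional $\cP(\bs u,\mu)$ becomes
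\[
P(\bs v,y):=-\int\Omega\Big(\frac{x-y}k\Big)p\,v_x\ud x.
\]
For $\cE(\bs v)\le4$ we have $|P|+k|\partial_yP|\lesssim\|p\|_{L^2}$. Set $\Sigma:=\frac12(p^2+v_x^2-\sin^2v)$. Equation \eqref{eq:v} gives $(pv_x)_t=N\Sigma_x-Np^2/k$. Hence, for fixed $y$,
\begin{equation}\label{eq:Pt}
\ddt P(\bs v(t),y)=\frac{N(y)}k\int\Big(\vartheta\Big(\frac{x-y}k\Big)p^2+\vartheta'\Big(\frac{x-y}k\Big)\Sigma\Big)\ud x.
\end{equation}

\begin{lemma}\label{lem:P}
Under the assumptions of Lemma~\ref{lem:virial}, $|P(\bs v(t),x_1(t))|\lesssim\theta$, and the oscillation of $P(\bs v(t),x_1(t))$ on $J$ is $O(\eta/k+e^{-k/4})$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:coer}. At times when $z\le k/2$, we have $\|V\|_{H^1(x\ge x_1+k)}\lesssim\theta$. At such times, \eqref{eq:Pt}, \eqref{eq:coer} and \eqref{eq:mod} give
\[
\Big|\ddt P(\bs v(t),x_1(t))\Big|\lesssim\frac{N(x_1)}k\,\theta^2.
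\]
Consider a compact subinterval of $J$. If $z<k/2$ throughout, we integrate this bound using Lemma~\ref{lem:virial}. Otherwise we integrate it before the first and after the last time at which $z\ge k/2$. At these two times $|P|\lesssim e^{-k/4}$.
\end{proof}

\subsection{Choice of the parameters}
Let $\varepsilon>0$. We fix the following constants, in this order.
\begin{enumerate}[label=(\roman*)]
\item We take $T\ge1/\varepsilon$ such that $d_S(\tau)\le\varepsilon/2$ for $|\tau|\ge T$, and $\int_{|\tau|\ge T}\int S_\tau^2\le\varepsilon/10$.
\item We take $\eta\le\min(\eta_1,\varepsilon/2)$ such that $2\eta<\min_{|\tau|\le T}d_S$. We also require that the oscillation in Lemma~\ref{lem:P} be at most $\varepsilon/(5k)$ for large $k$.
\item We take $T_1>T$ such that $d_S(\tau)<\eta/4$ for $|\tau|\ge T_1$, and set $m:=\min_{|\tau|\le T_1}d_S$. Thus $0<m<\eta/4$. We then take $T_2>T_1$ with $d_S(T_2)\le m/4$.
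\item We take $\varepsilon_1\le\min(m/4,1/10)$, small enough in terms of $\varepsilon$ and $T_2$. We set $\varepsilon':=\varepsilon_1/(2C_{T_2})$, where $C_{T_2}\ge1$ comes from Lemma~\ref{lem:collision}.
\item By \eqref{eq:coer}, there is $K=K(\eta)$ such that $\cE(\bs v)\le4$ and $d(\bs v)=\eta$ imply $\|v\|_{H^1}\le K$. We take the number $\delta$ given by Proposition~\ref{prop:rigid} for $K$ and $\varepsilon'$.
\item We take $k_0\ge\max(k_1,1/\varepsilon')$, large enough in terms of the previous constants.
\end{enumerate}
We will choose $c\le1/k_0$. Then $n=0$ for $k<k_0$, so we assume from now on that $k\ge k_0$.

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:past}, $\cE(\bs v)=4$ and $d(\bs v(t))\to0$ as $t\to-\infty$. By Theorem~\ref{thm:JL}, the solution is global and scatters forward in time. In particular $\|v(t)\|_{L^\infty}\to0$ as $t\to+\infty$. On the other hand, $\sup_x\iota v\ge2$ in the setting of Lemma~\ref{lem:mod}. So $d(\bs v(t))>\eta$ for all large $t$.

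Set $s_0:=-\infty$. We construct inductively times $s_{j-1}<r_j<t_j<s_j$, where $r_j$ and $s_j$ mark the beginning and the end of the $j$-th collision, and $d(\bs v(s_j))\le m/2$. Given $s_{j-1}$, let $r_j$ be the first later time at which $d(\bs v(r_j))=\eta$. Set
\[
A_j:=\cA(\bs v(r_j),x_1(r_j)).
\]
Proposition~\ref{prop:A}, applied on $(-\infty,r_1]$, gives $|A_1|\lesssim1/k$. Assume that
\begin{equation}\label{eq:boot}
|A_j|\le\delta.
\end{equation}

\smallskip\noindent\textbf{Step 1} (The next collision).
By Proposition~\ref{prop:rigid}, there are $\sigma_j=\pm1$ and $\tau_j,y_j\in\bR$ such that
\[
\|\bs v(r_j)-\sigma_j\bs S(\tau_j,\cdot-y_j)\|\le\varepsilon'.
\]
Thus $|d_S(\tau_j)-\eta|\le\varepsilon'$, which implies $T<|\tau_j|<T_1$. Let $\tau(t):=\tau_j+N(y_j)(t-r_j)$. Lemma~\ref{lem:collision} gives
\begin{equation}\label{eq:shadow}
\|\bs v(t)-\sigma_j\bs S(\tau(t),\cdot-y_j)\|\le\varepsilon_1\qquad\text{for }|\tau(t)|\le T_2.
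\end{equation}
Define $t_j$ and $s_j$ by $\tau(t_j)=0$ and $\tau(s_j)=T_2$. Let $\mu_j:=e^{y_j/k}$, so that $N(y_j)=k/\mu_j$. By (iii), (iv) and \eqref{eq:shadow}, $d(\bs v(s_j))\le m/2$.

We check that this collision takes place after $r_j$. The time interval $\{|\tau(t)|\le T_1\}$ contains $r_j$, and on it $d(\bs v(t))\ge3m/4$. So it does not contain $s_{j-1}$, and hence $t_j>s_{j-1}$. We have $d(\bs v(t_j))>\eta$, whereas $d\le\eta$ between $s_{j-1}$ and $r_j$. Hence $t_j>r_j$. This means that $\tau_j<-T$, and so $I_j\subset(r_j,s_j)$.

The function $S(\tau,\cdot)$ has the sign of $\tau$. By \eqref{eq:shadow} and $\sup_x\iota v\ge2$, the sign $\iota$ equals $-\sigma_j$ at time $r_j$ and $\sigma_j$ at time $s_j$. It is constant between $s_{j-1}$ and $r_j$, and it equals $1$ near $t=-\infty$. Therefore $\sigma_j=(-1)^j$, and \eqref{eq:main1} holds for this $j$. Moreover, $d\le\varepsilon$ on $(s_{j-1},s_j]\setminus I_j$, by (i), (ii) and \eqref{eq:shadow}.

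\smallskip\noindent\textbf{Step 2} (Variation of $\cA$ over one cycle).
At the times $r_j$ and $s_j$ we have $|v(x_1)|\ge1$. So \eqref{eq:shadow} implies
\begin{equation}\label{eq:jump}
|x_1(r_j)-y_j|+|x_1(s_j)-y_j|\lesssim_{T_2}1.
\end{equation}
By \eqref{eq:Ay}, switching the second argument of $\cA$ between $x_1$ and $y_j$ at these times changes its value by $O_{T_2}(1/k)$. The interval $[r_j,s_j]$ has length at most $2T_2/N(y_j)$, and on it $\|v\|_{H^1}\lesssim_{T_2}1$. By \eqref{eq:Acoll}, $\cA(\bs v(t),y_j)$ varies by $O_{T_2}(1/k)$ on this interval. On $[s_j,r_{j+1}]$ we apply Proposition~\ref{prop:A}. Altogether, there is a constant $C_1$, depending only on $\varepsilon$, such that
\[
|A_1|\le\frac{C_1}k,\qquad|A_{j+1}-A_j|\le\frac{C_1}k.
\]

Let $c:=\min(\delta/C_1,1/k_0)$. By induction, $|A_j|\le C_1j/k\le\delta$ for all $j\le\lfloor ck\rfloor$. Thus \eqref{eq:boot} holds for all these $j$, and the theorem follows from Step 1.
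\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recoil}]
We follow $kP$ through the same cycles. As the second argument we use $x_1(t)$ between collisions, and $y_j$ on $[r_j,s_j]$. By Lemma~\ref{lem:P}, $P\to0$ as $t\to-\infty$. By (ii), $kP$ changes by at most $\varepsilon/5$ between $s_{j-1}$ and $r_j$.

On $[r_j,t_j]$, formulas \eqref{eq:Pt} and \eqref{eq:shadow} give
\[
kP(\bs v(t_j),y_j)-kP(\bs v(r_j),y_j)=\int_{\tau_j}^0\!\int S_\tau^2\ud x\ud\tau+O_{T_2}\Big(\varepsilon_1+\frac1k\Big).
\]
By \eqref{eq:S}, (i), (iv) and (vi), the right side differs from $\pi^2$ by at most $\varepsilon/5$. The same is true for the increment of $kP$ on $[t_j,s_j]$.

It remains to estimate the effect of switching the second argument. The function $S_\tau S_x$ is odd in $x$ and decays exponentially, and $\Omega'(s)=1+O(|s|)$. Hence, for $t\in\{r_j,s_j\}$ and $|y-y_j|\lesssim_{T_2}1$,
\[
k|\partial_yP(\bs v(t),y)|=\Big|\int\Omega'\Big(\frac{x-y}k\Big)p\,v_x\Big|\lesssim_{T_2}\varepsilon_1+\frac1k.
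\]
By \eqref{eq:jump}, (iv) and (vi), the two switches together change $kP$ by at most $\varepsilon/5$. Up to time $t_j$ there are $2j-1$ half-collisions, so
\[
\big|kP(\bs v(t_j),y_j)-(2j-1)\pi^2\big|\le\varepsilon j.
\]
This is \eqref{eq:recoil}.

To prove \eqref{eq:sharp}, recall that $\bs v(t_j)$ is within $\varepsilon$ of $\sigma_j\bs S(0,\cdot-y_j)$. So it suffices to consider profiles $\widetilde{\bs S}=\iota\bs S(\tau,\cdot-y)$ lying within $2\varepsilon$ of $\sigma_j\bs S(0,\cdot-y_j)$. For small $\varepsilon$, this forces $|\tau|+|y-y_j|\lesssim1$. By oddness again, $P(\widetilde{\bs S},y_j)=O(1/k)$. The functional $P(\cdot,y_j)$ is Lipschitz on $\{\cE\le4\}$ with a universal constant. Therefore
\[
\frac jk\lesssim P(\bs v(t_j),y_j)\lesssim\|\bs v(t_j)-\widetilde{\bs S}\|+\frac1k,
\]
which gives \eqref{eq:sharp} for $j\ge j_0$.
\end{proof}

\appendix
\section{Cauchy theory}\label{sec:cauchy}
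Equation \eqref{eq:wm} is locally well-posed in the energy space, and the flow preserves smoothness, see \cite{ST94} and \cite[Section 2]{JL18}. On a compact time interval, any solution is therefore a limit in the energy norm of smooth equivariant wave maps that are constant outside a compact set. For these solutions $u=O(r^k)$ at the origin. So $\bs v$ vanishes for large $x$, and it is $O(e^x)$, together with its derivatives, as $x\to-\infty$. Since $N$ grows only like $e^{|x|/k}$, all our integrations by parts are justified for them.

The identities in the proofs of Lemmas~\ref{lem:collision} and \ref{lem:virial}, and formula \eqref{eq:Pt}, are exact and do not use the bound $\cE\le4$. After integration in time, and integration by parts in the terms containing second derivatives, they involve only quantities that are continuous on $H^1\times L^2$. The same holds for \eqref{eq:flux} tested against a compactly supported function of $(t,a)$. Indeed, the integral equations for $\psi$ and $\phi$ show that $\psi_1,\phi_2\in L^\infty$ and $\psi_2,\phi_1\in L^2\cap L^\infty$ depend continuously on $\bs v$. Hence these identities extend to all solutions of finite energy.

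\end{document}
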